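\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Db}{\overline{\mathbb D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Hi}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}

\title{All Smooth Lorentzian Einstein--Weyl Structures in 3 Dimensions,\\
and the Nonlinear Graviton without Analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Cartan, a Lorentzian Einstein--Weyl $3$-manifold is locally the solution space of an ODE $y'''=H(t,y,y',y'')$ with
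\[
\text{\sf W\"unschmann}(H)\equiv0\equiv\text{\sf Cartan}(H).
\]
We give the general local $C^\infty$ solution of these equations: it is produced by an explicit contraction from $2$ free functions on a cylinder. This follows from a local twistor correspondence which needs neither real analyticity nor any global hypothesis, and which also covers self-dual conformal structures of signature $(2,2)$ and projective surfaces. As a consequence, every smooth Lorentzian Einstein--Weyl germ extends to a conformally compact, globally hyperbolic structure on $S^2\times\R$, every smooth self-dual germ of signature $(2,2)$ extends to a self-dual Zollfrei structure on $S^2\times S^2$, and every smooth germ of projective surface extends to a Zoll structure on $S^2$. The main tool is a Newlander--Nirenberg theorem up to the totally real edge of a wedge.
\end{abstract}

\section{Introduction}

A {\it Weyl structure} on a $3$-manifold $M$ consists of a conformal class $[g]$ and a torsion-free connection with $\nabla g=2A\otimes g$ for some $1$-form $A$. It is {\it Einstein--Weyl} if
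\begin{equation}\label{EW}
R_{(\mu\nu)}-\tfrac13Rg_{\mu\nu}=0.
\end{equation}
Cartan~\cite{Cartan} reduced the Lorentzian case of~\eqref{EW} to the vanishing of two point invariants of a third order ODE $y'''=H(t,y,y',y'')$, the W\"unschmann invariant $\mathsf W$ and the Cartan invariant $\mathsf C$. Merker and Nurowski~\cite[Question~4.2]{MN} ask how to solve $\mathsf W(H)\equiv0\equiv\mathsf C(H)$, and they construct solutions involving $9$ functions of one variable. We obtain all smooth solutions.

Throughout, {\it smooth} means $C^\infty$, and $\Hi$ is the Hilbert transform, $\Hi({\rm e}^{ims})=-i\operatorname{sgn}(m)\,{\rm e}^{ims}$.

\begin{Theorem}\label{ThmODE}
Let $a(t,y)$, $b(t,y)$ be smooth real functions on $(\R/2\pi\mathbb Z)\times\R$, supported in $|y|\leqslant\frac14$ and sufficiently small in the $C^\infty$ topology. For $(c_0,c_1,c_2)$ near $0$, the equations
\begin{equation}\label{BishopEW}
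\begin{aligned}
t(s)&=s-\Hi\big[a(t,y)\big](s),\\
y(s)&=c_0+c_1\cos s+c_2\sin s-\Hi\big[b(t,y)\big](s)
\end{aligned}
\end{equation}
have a unique solution with $t-s$ and $y$ of period $2\pi$, and Picard iteration converges to it.
\begin{enumerate}\itemsep=0pt
\item[$(1)$] The curves $s\mapsto(t(s),y(s))$ are the solutions of an ODE $y'''=H_{a,b}(t,y,y',y'')$ with $\mathsf W\equiv0\equiv\mathsf C$. Hence the parameters $(c_0,c_1,c_2)$ are coordinates on an Einstein--Weyl manifold.
\item[$(2)$] Every smooth solution $H$ of $\mathsf W(H)\equiv0\equiv\mathsf C(H)$ is, near each point of its domain, point equivalent to some $H_{a,b}$. Every smooth Lorentzian Einstein--Weyl $3$-manifold arises locally from~\eqref{BishopEW}.
\end{enumerate}
\end{Theorem}

Part (1) is a coordinate form of the holomorphic disk construction of LeBrun--Mason~\cite{LM09} and Nakata~\cite{Nakata}. The new statement is (2). The pair $(a,b)$ is not unique. Its values along an entire circle enter the germ of $H$, so there is no conflict with Cartan's count of $4$ germs of functions of $2$ variables.

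The same proof applies to two further geometries, and it shows that local solutions always extend to global ones of a very special kind.

\begin{Theorem}\label{ThmGlobal}
\leavevmode
\begin{enumerate}\itemsep=0pt
\item[$(1)$] Each point of a smooth Lorentzian Einstein--Weyl $3$-manifold has a neighborhood isomorphic to an open subset of a smooth, conformally compact, globally hyperbolic Einstein--Weyl manifold $S^2\times\R$, all of whose spacelike geodesics are closed.
\item[$(2)$] Each point of a smooth self-dual conformal $4$-manifold of signature $(2,2)$ has a neighborhood isomorphic to an open subset of a smooth self-dual conformal manifold $S^2\times S^2$, all of whose null geodesics are closed.
\item[$(3)$] Each point of a surface with a smooth projective structure has a neighborhood isomorphic to an open subset of a smooth Zoll projective $S^2$.
\end{enumerate}
In $(1)$ and $(2)$, any finite collection of germs can be realized in one and the same manifold.
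\end{Theorem}

\begin{Corollary}\label{CorAn}
Every smooth structure as in $(1)$ or $(2)$ is, on a fixed neighborhood of any given point, a $C^\infty$ limit of real analytic solutions of the same equations.
\end{Corollary}

In case (2) the equations are ultrahyperbolic, so that one cannot extend or approximate solutions by means of a Cauchy problem.

The local twistor correspondences of Penrose~\cite{Penrose} and Hitchin~\cite{Hitchin} begin by complexifying the manifold. In indefinite signature they therefore reach only the real analytic solutions. LeBrun and Mason~\cite{LM02,LM07,LM09} treat smooth solutions, by replacing rational curves with holomorphic disks attached to a totally real submanifold. To recover these data from the geometry, they assume that it is Zoll, Zollfrei, or conformally compact and globally hyperbolic. Theorem~\ref{ThmGlobal} says that these global hypotheses impose no local restriction at all.

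The missing local ingredient is the existence of first integrals of the Lax pair which are holomorphic in the spectral parameter on a disk and smooth up to its boundary. The closest earlier result is due to Bohr, Monard and Paternain~\cite{BMP}. They construct such integrals for the geodesic flow of a small Riemannian disk, by comparing it with a Euclidean one and inverting the normal operator of the X-ray transform. The analogous eigenfunctions are needed in the inverse scattering scheme of Manakov and Santini~\cite{MS}, whose system is a normal form of~\eqref{EW}, {\em see}~\cite{DFK}. There they have been constructed for special reductions: for the Pavlov equation~\cite{GSW}, and away from the real axis for the dispersionless KP equation~\cite{GS}.

In Theorem~\ref{ThmMain} we construct these integrals for a general class of Lax systems, in any dimension. The problem becomes one of finding holomorphic coordinates on a wedge which are smooth up to its edge. For smooth boundaries, such coordinates exist under pseudoconvexity assumptions~\cite{Catlin,HJ} and may fail to exist otherwise~\cite{Hill}. The flat model near an edge is the involutive structure studied by Eastwood and Graham~\cite{EG}. We show that a suitable wedge is Stein, solve $\db$ in $L^2$, and gain smoothness at the edge by an iteration which repeatedly pushes the solution into the interior. For the standard complex structure, the idea of deducing smooth solvability from $L^2$ estimates on a sequence of domains is found in Dufresnoy~\cite{Dufresnoy}. Our smoothing uses the kernel of Stein's extension operator~\cite{Stein}.

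\section{Lax systems: a summary}\label{SecLax}

Fix integers $n,k\geqslant1$, let $\D\subset\C$ be the open unit disk, and consider the real vector space
\[
V:=\big\{x(\lambda)=x_0+x_1\lambda+\dots+x_k\lambda^k\colon\ x_j\in\C^n,\ \bar x_j=x_{k-j}\big\}
\]
of dimension $n(k+1)$. It consists of the holomorphic maps $\Db\to\C^n$ for which $\lambda^{-k/2}x(\lambda)$ is real on $S^1$. We put $|x|:=\max_{S^1}|x(\lambda)|$.

\begin{Definition}
A {\it Lax system of type $(n,k)$} on a manifold $M$ consists of complex $1$-forms
\[
\theta^0=\dd\lambda+\gamma_0+i\gamma_1\lambda-\bar\gamma_0\lambda^2,\qquad
\big(\theta^1,\dots,\theta^n\big)=e(\lambda)
\]
on $M\times\C$, where $e$ is a smooth $V$-valued coframe on $M$ and $\gamma_0$, $\gamma_1=\bar\gamma_1$ are smooth $1$-forms on $M$, such that
\begin{equation}\label{Frob}
\dd\theta^\alpha\wedge\Theta=0,\qquad 0\leqslant\alpha\leqslant n,\qquad \Theta:=\theta^0\wedge\dots\wedge\theta^n.
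\end{equation}
A {\it first integral} is a smooth function $F$ with $\dd F\wedge\Theta=0$. It is then holomorphic in $\lambda$.
\end{Definition}

On $M\times S^1$, the forms $\theta^0/(i\lambda)$ and $\lambda^{-k/2}\theta^j$ are real and independent. Since~\eqref{Frob} is polynomial in $\lambda$, it holds exactly when they define a foliation $\mathcal F$ of $M\times S^1$, of codimension $n+1$. We call the projections to $M$ of its leaves the {\it distinguished submanifolds}. The following three examples are classical. In each of them we work in a local frame, and $\theta^0=0$ defines the horizontal spaces of a connection on a bundle of projective lines.

\begin{enumerate}\itemsep=0pt
\item[(EW)] {\it Type $(1,2)$.} For a Lorentzian Weyl structure, write $g=4|e_0|^2-e_1^2$. The null planes are given by $e(\lambda)=0$, $\lambda\in S^1$, and $\theta^0$ comes from the Weyl connection. Then~\eqref{Frob} is equivalent to~\eqref{EW}, and the distinguished submanifolds are the totally geodesic null surfaces~\cite{Cartan,Hitchin}.
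\item[(SD)] {\it Type $(2,1)$.} For a metric of signature $(2,2)$, the equations $e(\lambda)=0$ describe one of the two families of totally null planes, the $\beta$-planes, and $\theta^0$ comes from the Levi-Civita connection. Then~\eqref{Frob} is equivalent to self-duality, and the distinguished submanifolds are the $\beta$-surfaces~\cite{LM07,Penrose}.
\item[(P)] {\it Type $(1,1)$.} For a torsion-free connection on a surface, the equations $e(\lambda)=0$ describe the tangent lines. Here~\eqref{Frob} is automatic, and the distinguished submanifolds are the geodesics.
\end{enumerate}

\begin{Lemma}\label{LemDet}
In these three cases, the geometry at a point is determined, through linear equations, by the $2$-jets of finitely many distinguished submanifolds through that point.
\end{Lemma}

\begin{proof}
Five null planes in dimension $3$, or three $\beta$-planes in dimension $4$, determine $g$ up to a factor. Two Weyl connections for $[g]$ differ by $\nu(X)Y+\nu(Y)X-g(X,Y)\nu^\sharp$ for a $1$-form $\nu$. If a null surface is totally geodesic for both, then $\nu^\sharp$ is tangent to it, so three such surfaces force $\nu=0$. Finally, the geodesic equation of a projective surface is cubic in the slope, so four directions determine it.
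\end{proof}

We use Cartan's theorem in the following form~\cite{Cartan,Tod}. A smooth third order ODE satisfies $\mathsf W\equiv0\equiv\mathsf C$ if and only if its local solution space has a Lorentzian Einstein--Weyl structure for which the solutions through each point of the plane form a totally geodesic null surface. The plane is then locally the leaf space of $\mathcal F$, and the solutions are the images of the circles $\{x\}\times S^1$. The expressions of $\mathsf W$ and $\mathsf C$, which we will not need, are in~\cite[Section~3]{MN}.

The {\it flat} Lax system is $\theta^0=\dd\lambda$, $e=\dd x$ on $M=V$. It has the first integrals
\[
\Phi_0(x,\lambda):=(\lambda,x(\lambda))\in\C^{n+1}.
\]
With coordinates $\zeta=(\Lambda,Z)\in\C\times\C^n$, put
\[
\sigma:=1-|\Lambda|^2,\qquad Y:=Z-\Lambda^k\bar Z,\qquad P_0:=\{\sigma=0,\ Y=0\}.
\]
Then $P_0=\Phi_0(V\times S^1)$ is totally real, of dimension $n+1$. We will also use the slice
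\[
\Sigma:=\big\{z+\bar z\lambda^k\colon\ z\in\C^n\big\}\subset V,
\]
with coordinate $z$. The map $\Phi_0\colon\Sigma\times\D\to\D\times\C^n$ is a diffeomorphism, with inverse
\begin{equation}\label{inverse}
z=\frac{Y}{1-|\Lambda|^{2k}},\qquad\lambda=\Lambda.
\end{equation}

\section{Solving the $\db$-equation up to the edge of a wedge}\label{SecWedge}

Let $\ell$ run through the $4n$ functions $\pm\operatorname{Re}Y^j$, $\pm\operatorname{Im}Y^j$. For a constant $K$ and $1\leqslant\kappa\leqslant2$, define
\[
\rho_{\ell,\kappa}:=\ell+|Y|^2-\kappa K\sigma,\qquad
\Omega_\kappa:=\big\{|\zeta|<1+\kappa,\ \rho_{\ell,\kappa}<0\text{ for all }\ell\big\}.
\]
On $\Omega_\kappa$ we have
\begin{equation}\label{cone}
\sigma>0,\qquad|Y|\leqslant2\sqrt{2n}\,K\sigma.
\end{equation}
Thus the $\Omega_\kappa$ form an increasing family of wedges with edge in $P_0$, contained in the compact set $Q:=\{|\Lambda|\leqslant1,\ |\zeta|\leqslant3\}$.

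\begin{Lemma}\label{LemWedge}
One can fix $K=K(n,k)$ and $c>0$ so that:
\begin{enumerate}\itemsep=0pt
\item[$(1)$] the Levi forms of all $\rho_{\ell,\kappa}$ are positive definite on $Q$;
\item[$(2)$] $\Omega_\kappa$ is star-shaped with respect to every point of the ball $|\zeta|\leqslant\frac14$;
\item[$(3)$] if $\kappa<\kappa'$ and $\zeta\in\Omega_\kappa$, the ball of center $\zeta$ and radius $2c(\kappa'-\kappa)\sigma(\zeta)$ lies in $\Omega_{\kappa'}$, and $\frac12\sigma(\zeta)\leqslant\sigma\leqslant2\sigma(\zeta)$ on it;
\item[$(4)$] $\Omega_1$ contains $\Phi_0\big(\{|z|\leqslant\frac12\}\times\D\big)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) For fixed $\Lambda$, the function $\ell$ is real linear in $Z$, and
\[
|Y|^2=\big(1+|\Lambda|^{2k}\big)|Z|^2-2\operatorname{Re}\Big(\bar\Lambda^k\sum\big(Z^j\big)^2\Big).
\]
So the Levi form of $\ell+|Y|^2$ is at least $|\dd Z|^2$ on the kernel of $\dd\Lambda$. The remaining term of $\rho_{\ell,\kappa}$ adds $\kappa K|\dd\Lambda|^2$, and the sum is positive definite on $Q$ for large $K$.

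(2) Let $|p|\leqslant\frac14$ and $\zeta\in\Omega_\kappa$. The segment from $p$ to $\zeta$ lies in $\{|\Lambda|<1,\ |\zeta|<1+\kappa\}$. Where $|\Lambda|\leqslant\frac12$, we have $\rho_{\ell,\kappa}\leqslant42-\frac34K<0$. At a point $\zeta'$ of the segment where $|\Lambda|\geqslant\frac12$, the derivative of $|\Lambda|^2$ in the direction $\zeta'-p$ is at least $\frac14$, while that of $\ell+|Y|^2$ is bounded independently of $K$. Such points therefore form a final subsegment, along which $\rho_{\ell,\kappa}$ increases to $\rho_{\ell,\kappa}(\zeta)<0$ if $K$ is large.

(3) We have $\rho_{\ell,\kappa'}(\zeta)\leqslant-(\kappa'-\kappa)K\sigma(\zeta)$, and all the functions involved are uniformly Lipschitz near $Q$.

(4) On this set $|Z|\leqslant1$ and $|Y|\leqslant k\sigma/2$, so $\rho_{\ell,1}\leqslant\big(k/2+k^2/4-K\big)\sigma<0$.
\end{proof}

Write $\|\cdot\|_{r,\kappa}$ for the norm of the Sobolev space $H^r(\Omega_\kappa)$. Consider smooth {\em commuting} vector fields
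\begin{equation}\label{L}
L_\alpha=\frac{\partial}{\partial\bar\zeta^\alpha}+\sum_\beta\mu_\alpha^\beta\frac{\partial}{\partial\zeta^\beta},\qquad0\leqslant\alpha\leqslant n,
\end{equation}
on $\Omega_2$, whose coefficients vanish to infinite order at the edge:
\begin{equation}\label{flat}
|\nabla^r\mu|\leqslant M_{r,m}\,\sigma^m,\qquad r,m\geqslant0.
\end{equation}
Put $Lu:=(L_\alpha u)_\alpha$, and call $f=(f_\alpha)_\alpha$ {\it closed} if $L_\alpha f_\beta=L_\beta f_\alpha$.

\begin{Proposition}\label{PropDbar}
There is $c_*=c_*(n,k)>0$ such that, if $\|\mu\|_{C^3(\Omega_2)}\leqslant c_*$, then for every closed $f\in\bigcap_rH^r(\Omega_2)$ there is a function $v$ on $\Omega_1$ with
\[
Lv=f,\qquad\|v\|_{r,1}\leqslant C_r\|f\|_{2r+2,2}\quad\text{for all }r\geqslant0.
\]
The constant $C_r$ depends only on $n$, $k$, $r$ and the bounds in~\eqref{flat}.
\end{Proposition}

\begin{proof}
In Steps 1--3 we take $1\leqslant\kappa<\kappa'\leqslant2$, put $h:=\kappa'-\kappa$, and let $f\in\bigcap_rH^r(\Omega_{\kappa'})$ be closed. Constants $C$ may depend on the orders of differentiation, but not on $\kappa$, $\kappa'$, $f$, or on the parameters $\delta$ and $j$ below.

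\smallskip
{\it Step $1$: an $L^2$ solution.} The $L_\alpha$ span the $(0,1)$ vectors of an integrable almost complex structure $J$, so $(\Omega_{\kappa'},J)$ is a complex manifold by the Newlander--Nirenberg theorem. The Levi form of a function depends only on the $1$-jet of $J$. Hence, for small $c_*$, the functions $\rho_{\ell,\kappa'}$ and $|\zeta|^2$ are uniformly strictly plurisubharmonic for $J$. Then
\[
-\sum_\ell\log(-\rho_{\ell,\kappa'})-\log\big((1+\kappa')^2-|\zeta|^2\big)
\]
is a smooth strictly plurisubharmonic exhaustion, and $(\Omega_{\kappa'},J)$ is Stein.

We use H\"ormander's theorem in the following form~\cite{Demailly,Hormander}. On a Stein manifold with any K\"ahler form $\omega$, if $i\partial\db\varphi+\operatorname{Ric}\omega\geqslant\omega$, then every $\db$-closed $(0,1)$-form $f$ of finite weighted norm is $\db u$ for some $u$ with $\int|u|^2{\rm e}^{-\varphi}\leqslant\int|f|^2{\rm e}^{-\varphi}$. The form $\omega:=i\partial_J\db_J|\zeta|^2$ is uniformly equivalent to the Euclidean one, and its curvature is bounded in terms of $\|\mu\|_{C^3}$. So a fixed multiple of $|\zeta|^2$ serves as $\varphi$, and we get
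\[
Lu=f,\qquad\|u\|_{0,\kappa'}\leqslant C\|f\|_{0,\kappa'}.
\]

{\it Step $2$: growth at the edge.} The operator $L$ is uniformly overdetermined elliptic, so $u$ is smooth in $\Omega_{\kappa'}$. For $\zeta\in\Omega_\kappa$ and $d:=ch\sigma(\zeta)$, the rescaled interior estimate gives
\[
d^{r+1}\|u\|_{H^{r+1}(B(\zeta,d))}\leqslant C\big(\|u\|_{L^2(B(\zeta,2d))}+\|f\|_{H^r(B(\zeta,2d))}\big).
\]
By Lemma~\ref{LemWedge}(3), $\Omega_\kappa$ is covered by a family of such balls whose doubles lie in $\Omega_{\kappa'}$ and have bounded overlap. Summing the squares bounds the first term in
\begin{equation}\label{growth}
\sum_{i\leqslant r+1}\big\|\sigma^{r+1}\nabla^iu\big\|_{0,\kappa}+\big\|\db u\big\|_{r,\kappa}\leqslant Ch^{-r-1}\|f\|_{r,\kappa'}.
\end{equation}
Here and below, $\partial$ and $\db$ are the {\em standard} operators. The bound for the second term, which carries no weight, follows from $\db u=f-\mu\,\partial u$ and~\eqref{flat}.

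\smallskip
{\it Step $3$: smoothing.} Let $\tau_t(\zeta):={\rm e}^{-t}\zeta$ for $0\leqslant t\leqslant1$. This map sends $\Omega_\kappa$ into itself by Lemma~\ref{LemWedge}(2), and
\begin{equation}\label{push}
\sigma\circ\tau_t\geqslant\max(\sigma,t/2).
\end{equation}
Put
\[
G(t):=L(u\circ\tau_t)={\rm e}^{-t}\big[\big(\db u\big)\circ\tau_t+\mu\cdot(\partial u)\circ\tau_t\big],\qquad G(0)=f.
\]
Differentiate $G$ at most $m$ times in $t$ and at most $r$ times in $\zeta$. By~\eqref{flat} and~\eqref{push}, the derivatives of $\mu$ which occur are bounded by $C(\sigma\circ\tau_t)^{r+m+1}$. The result is therefore bounded pointwise by
\[
C\bigg(\sum_{i\leqslant r+m}\big|\nabla^i\db u\big|+\sigma^{r+m+1}\sum_{i\leqslant r+m+1}\big|\nabla^iu\big|\bigg)\circ\tau_t,
\]
and~\eqref{growth} yields
\begin{equation}\label{G}
\big\|\partial_t^iG(t)\big\|_{r,\kappa}\leqslant Ch^{-r-m-1}\|f\|_{r+m,\kappa'},\qquad i\leqslant m,\quad0\leqslant t\leqslant1.
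\end{equation}

By~\cite[Chapter~VI, Section~3.2]{Stein}, there is a continuous, rapidly decreasing function $\phi$ on $[1,\infty)$ with $\int\phi=1$ and $\int t^i\phi(t)\,\dd t=0$ for all $i\geqslant1$. For $0<\delta<1$, set
\[
S_\delta u:=\int_1^{1/\delta}\phi(t)\,u\circ\tau_{\delta t}\,\dd t,\qquad\text{so that}\qquad LS_\delta u=\int_1^{1/\delta}\phi(t)\,G(\delta t)\,\dd t.
\]
For all $r,m\geqslant0$ we have
\begin{align}
\|S_\delta u\|_{r,\kappa}&\leqslant C(\delta h)^{-r-1}\|f\|_{r,\kappa'},\label{S1}\\
\|f-LS_\delta u\|_{r,\kappa}&\leqslant C\delta^mh^{-r-m-1}\|f\|_{r+m,\kappa'}.\label{S2}
\end{align}
Indeed, \eqref{S1} follows from~\eqref{growth}, because $\sigma\circ\tau_{\delta t}\geqslant\delta/2$ in the integral. For~\eqref{S2}, expand $G(\delta t)$ at $0$ by Taylor's formula with a remainder of order $m$, apply~\eqref{G}, and note that truncation at $1/\delta$ changes each moment of $\phi$ by $O(\delta^m)$.

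\smallskip
{\it Step $4$: iteration.} Now let $f$ be as in the statement, and put
\[
\kappa_j:=1+2^{-j},\qquad\delta_j:={\rm e}^{-(j+1)^3},\qquad f_0:=f.
\]
Given a closed $f_j$ on $\Omega_{\kappa_j}$, let $u_j$ be the solution from Step~1, and define on $\Omega_{\kappa_{j+1}}$
\[
v_j:=S_{\delta_j}u_j,\qquad f_{j+1}:=f_j-Lv_j.
\]
Then $f_{j+1}$ is closed. For $m=0$, estimate~\eqref{S2} loses no derivative, so by induction
\[
\|f_j\|_{r,\kappa_j}\leqslant{\rm e}^{Cj^2}\|f\|_{r,2}\qquad\text{for every }r.
\]
For $j\geqslant1$, we insert this bound for $f_{j-1}$ in~\eqref{S2} with $m=r+2$, and then use~\eqref{S1}:
\begin{gather*}
\|f_j\|_{r,\kappa_j}\leqslant{\rm e}^{Cj^2}\delta_{j-1}^{r+2}\|f\|_{2r+2,2},\\
\|v_j\|_{r,1}\leqslant{\rm e}^{Cj^2}\delta_j^{-r-1}\delta_{j-1}^{r+2}\|f\|_{2r+2,2}\leqslant{\rm e}^{C'j^2-j^3}\|f\|_{2r+2,2}.
\end{gather*}
The term $v_0$ is bounded by~\eqref{S1}. Hence $v:=\sum v_j$ converges in every $H^r(\Omega_1)$, with the stated bound. Since $f_j\to0$, we have $Lv=f$.
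\end{proof}

\section{The twistor correspondence for smooth Lax systems}\label{SecMain}

Take any Lax system of type $(n,k)$ and any point of $M$. Identify a neighborhood of this point with a neighborhood of $0\in V$, in such a way that $e=\dd x$ at $0$. Pull the system back by $x\mapsto\eps x$, and divide $e$ by $\eps$. On any given ball in $V$, this defines Lax systems $\theta_\eps$ for all small $\eps$. They depend smoothly on $\eps$, the system $\theta_0$ is flat, and for $\eps\neq0$ the germ of $\theta_\eps$ along $\{0\}\times\C$ is isomorphic to the given one.

\begin{Theorem}\label{ThmMain}
Let $\eta>0$. There is a ball $B\subset V$ about $0$ and, for all small $\eps$, there are smooth maps
\[
F_\eps\colon\ \overline B\times\Db\to\C^{n+1},\qquad\iota_\eps\colon\ P_0\to\C^{n+1}
\]
such that:
\begin{enumerate}\itemsep=0pt
\item[$(1)$] the components of $F_\eps$ are first integrals of $\theta_\eps$;
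\item[$(2)$] $\iota_\eps$ is a totally real embedding, equal to the inclusion for $|Z|\geqslant\eta$;
\item[$(3)$] $F_\eps$ restricts to a submersion $B\times S^1\to\iota_\eps(P_0)$ which defines the foliation $\mathcal F_\eps$ of $\theta_\eps$;
\item[$(4)$] as $\eps\to0$, $F_\eps$ tends to $\Phi_0$ and $\iota_\eps$ tends to the inclusion, in the $C^\infty$ topology.
\end{enumerate}
\end{Theorem}

Thus the points of $M$ near the given one are holomorphic disks attached to a totally real submanifold of $\C^{n+1}$.

By a {\it family} we mean an object which is defined on any given compact set for all small $\eps$, and is jointly smooth in $\eps$ and the other variables. A family of self-maps of a manifold which preserves the boundary and is the identity for $\eps=0$ has an inverse family.

\begin{Lemma}\label{LemFol}
Let $X$ be $S^1$ or $\Db$, and let $V=T_\lambda\oplus E_\lambda$ be a splitting depending smoothly on $\lambda\in X$. Put $T:=\{(x,\lambda)\colon x\in T_\lambda\}$, and let $p_0\colon V\times X\to T$ be the projection along $E_\lambda$. Consider a family of foliations of $V\times X$, tangent to the boundary, whose leaves for $\eps=0$ are the fibers of $p_0$.

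Then $p_0$ extends to a family of submersions $p_\eps\colon V\times X\to T$ which define these foliations and are the identity on $T$. Each point is joined to its image by a path in a leaf which tends to the straight segment as $\eps\to0$, uniformly on compact sets.
\end{Lemma}

\begin{proof}
Give the leaves the metric induced by a Euclidean metric on $V\times\C$. For $x\in T_\lambda$ and $\xi\in E_\lambda$, project $\xi$ orthogonally to the tangent space of the leaf at $(x,\lambda)$, and let $\exp_\eps(x+\xi,\lambda)$ be the image of this vector under the exponential map of the leaf. This is a family of boundary preserving maps with $\exp_0={\rm id}$. Take $p_\eps:=p_0\circ\exp_\eps^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Call a function or form {\it negligible} if it vanishes to infinite order on $|\lambda|=1$.

\smallskip
{\it Step $1$: approximate first integrals.} Apply Lemma~\ref{LemFol} to $\mathcal F_\eps$, with $X=S^1$, $E_\lambda=\{x\colon x(\lambda)=0\}$ and $T_\lambda=E_\lambda^\perp$. Since $\Phi_0\colon T\to P_0$ is a diffeomorphism, we obtain a family of submersions
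\[
f_\eps:=\Phi_0\circ p_\eps\colon\ V\times S^1\to P_0
\]
defining $\mathcal F_\eps$, with $f_0=\Phi_0$. Write $f_\eps=\Phi_0+\eps h_\eps$. By Borel's lemma with parameters, $h_\eps$ extends to a family on $V\times\Db$ such that $\partial h_\eps/\partial\bar\lambda$ is negligible. Put $\Phi_\eps:=\Phi_0+\eps h_\eps$.

We claim that $\dd\Phi_\eps\wedge\Theta_\eps$ is negligible. This is clear for the terms containing $\dd\bar\lambda$. The coefficients of the other terms vanish on $|\lambda|=1$, because $f_\eps$ is constant along $\mathcal F_\eps$. Their $\bar\lambda$-derivatives are negligible, because $\Theta_\eps$ is polynomial in $\lambda$. So their Taylor series in $(\lambda,\bar\lambda)$ along the circle are holomorphic and vanish on the circle, hence are zero.

\smallskip
{\it Step $2$: passing to the wedge.} Restrict everything to $\Sigma\times\Db$. Since $\Phi_\eps$ maps $|\lambda|=1$ into $P_0$, the functions $\sigma\circ\Phi_\eps$ and $Y\circ\Phi_\eps$ are smoothly divisible by $1-|\lambda|^2$, and the first quotient is $1+O(\eps)$. By~\eqref{inverse}, the maps
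\[
\Psi_\eps:=\big(\Phi_0|_{\Sigma\times\D}\big)^{-1}\circ\Phi_\eps
\]
therefore extend to a family of boundary preserving self-maps of $\Sigma\times\Db$, with $\Psi_0={\rm id}$. By~\eqref{inverse} and~\eqref{cone}, $\Phi_0^{-1}(\Omega_2)$ is bounded in $\Sigma\times\D$. So for small $\eps$, the map
\[
\Phi_\eps^{-1}=\Psi_\eps^{-1}\circ\Phi_0^{-1}\colon\ \Omega_2\to\Sigma\times\D
\]
is defined and is a diffeomorphism onto its image. Its derivatives of order $r$ are $O(\sigma^{-r})$, and $1-|\lambda|^2$ is comparable to $\sigma$, uniformly in $\eps$.

The forms $\theta_\eps^0,\dots,\theta_\eps^n$, $\dd\bar\lambda$, $\dd\bar z$ make a complex coframe on $\Sigma\times\Db$, boundary included, since for $\eps=0$ they are $\dd\lambda$, $\dd z+\lambda^k\dd\bar z$, $\dd\bar\lambda$, $\dd\bar z$. Expanding in this coframe and using Step~1, we find
\[
\dd\Phi_\eps=N_\eps\theta_\eps+\eps\chi_\eps,
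\]
where $N_\eps$ is a family of invertible matrices and $\chi_\eps$ is a family of negligible forms. Transported to $\Omega_2$, the system is thus spanned by the components of $\dd\zeta-\eps\big(\Phi_\eps^{-1}\big)^*\chi_\eps$. Every derivative of $\big(\Phi_\eps^{-1}\big)^*\chi_\eps$ is $O(\sigma^m)$ for all $m$, uniformly in $\eps$. Solving for $\dd\zeta$, we see that the annihilator of the system is spanned by vector fields~\eqref{L} with
\begin{equation}\label{musmall}
|\nabla^r\mu|\leqslant C_{r,m}|\eps|\,\sigma^m.
\end{equation}
By~\eqref{Frob}, $[L_\alpha,L_\beta]$ is a combination of the $L_\gamma$. It has no $\partial/\partial\bar\zeta$ component, so it vanishes.

\smallskip
{\it Step $3$: exact first integrals on the slice.} For each $\beta$, the tuple $L\zeta^\beta=\big(\mu_\alpha^\beta\big)_\alpha$ is closed. By Proposition~\ref{PropDbar} and~\eqref{musmall}, there are functions $v^\beta$ on $\Omega_1$ with
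\[
L\big(\zeta^\beta-v^\beta\big)=0,\qquad\big\|v^\beta\big\|_{r,1}=O(\eps)\quad\text{for every }r.
\]
The Sobolev embedding theorem holds on $\Omega_1$, which is bounded and star-shaped with respect to a ball. So each derivative of $v=\big(v^\beta\big)$ is uniformly $O(\eps)$. By Lemma~\ref{LemWedge}(4), $\Phi_\eps=\Phi_0\circ\Psi_\eps$ maps $\{|z|\leqslant\frac14\}\times\D$ into $\Omega_1$. On this convex set, all derivatives of
\[
\widetilde F_\eps:=\Phi_\eps-v\circ\Phi_\eps
\]
are bounded. Hence $\widetilde F_\eps$ extends smoothly to $\{|z|\leqslant\frac14\}\times\Db$. Its components are first integrals of the restricted system, and $\widetilde F_\eps\to\Phi_0$ in $C^\infty$.

\smallskip
{\it Step $4$: leaving the slice.} If $k=1$, then $\Sigma=V$ and we take $F_\eps:=\widetilde F_\eps$. Let $k\geqslant2$. For $\lambda\in\Db$, let $E'_\lambda\subset V$ consist of the polynomials
\[
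\xi\longmapsto(\xi-\lambda)\big(1-\bar\lambda\xi\big)\,x'(\xi),
\]
where $x'$ runs through the space $V$ of type $(n,k-2)$. These subspaces have dimension $n(k-1)$ and depend smoothly on $\lambda$. For $|\lambda|<1$, a dimension count gives $E'_\lambda=\{x\colon x(\lambda)=0\}$. A nonzero polynomial $z+\bar z\xi^k$ has neither a zero in $\D$ nor a double zero on $S^1$. So $V=\Sigma\oplus E'_\lambda$ for all $\lambda\in\Db$.

The real tangent vectors $X$ with $e_\eps(X)\in E'_\lambda$ and $\theta_\eps^0(X)=0$ form a family of distributions $\mathcal K_\eps$ on $V\times\Db$. They are tangent to the boundary, by the form of $\theta^0$. In the interior, $\mathcal K_\eps$ is the set of all real vectors annihilated by $\theta_\eps$. It is therefore involutive by~\eqref{Frob}, and by continuity this holds up to the boundary. Lemma~\ref{LemFol} gives projections $q_\eps\colon V\times\Db\to\Sigma\times\Db$ along its leaves. On $B'\times\Db$, for a small ball $B'$ independent of $\eps$, put
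\[
F_\eps:=\widetilde F_\eps\circ q_\eps.
\]
Then $F_\eps\to\Phi_0\circ q_0=\Phi_0$. At points of $\Sigma\times\Db$ we have $\dd F_\eps\wedge\Theta_\eps=0$, because this holds on the slice and both $\dd F_\eps$ and $\theta_\eps$ annihilate $\mathcal K_\eps$. The flow of a vector field tangent to $\mathcal K_\eps$ preserves $F_\eps$, and by~\eqref{Frob} it preserves the span of $\theta_\eps$. Hence $\dd F_\eps\wedge\Theta_\eps=0$ everywhere.

\smallskip
{\it Step $5$: the totally real submanifold.} On $B'\times S^1$, the map $F_\eps$ is constant along $\mathcal F_\eps$. With $T$ as in Step~1, define $\iota'_\eps:=F_\eps\circ(\Phi_0|_T)^{-1}$ on $P_0\cap\{|Z|<\eta'\}$, for a small fixed $\eta'<\eta$. It tends to the inclusion, and $F_\eps=\iota'_\eps\circ f_\eps$ on $B\times S^1$ for a smaller fixed ball $B$. Interpolate between $\iota'_\eps$ and the inclusion with a fixed cutoff function, supported in $|Z|<\eta'$ and equal to $1$ near $Z=0$. This gives $\iota_\eps$. After shrinking $B$ once more, $F_\eps=\iota_\eps\circ f_\eps$ on $B\times S^1$, and (1)--(4) hold for small $\eps$.
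\end{proof}

\section{How to construct all the disks?}\label{SecBishop}

Near $P_0$, write $\Lambda={\rm e}^{i\tau}$ and $Z={\rm e}^{ik\tau/2}w$, where $(\tau,w)\in\C\times\C^n$ is identified with $\big(\tau+2\pi,(-1)^kw\big)$. Then $P_0$ is the real locus. Its small compactly supported perturbations are the graphs
\[
P_{a,b}:=\big\{\tau=t+ia(t,y),\ w=y+ib(t,y)\big\},
\]
where $a$ is real valued, $b$ is $\R^n$-valued, and $(a,b)$ goes to $\big(a,(-1)^kb\big)$ under $(t,y)\mapsto\big(t+2\pi,(-1)^ky\big)$. We call $(a,b)$ {\it admissible} if it is smooth, supported in $|y|\leqslant\frac14$, and sufficiently small in $C^\infty$.

For $c\in V$ with $|c|<\frac18$, consider Bishop's equation~\cite{Bishop} in the form
\begin{equation}\label{Bishop}
t(s)=s-\Hi\big[a(t,y)\big](s),\qquad y(s)={\rm e}^{-iks/2}c\big({\rm e}^{is}\big)-\Hi\big[b(t,y)\big](s),
\end{equation}
for functions with $t(s+2\pi)=t(s)+2\pi$ and $y(s+2\pi)=(-1)^ky(s)$. For odd $k$, the frequencies in the second equation are half-integers. For type $(1,2)$, this is~\eqref{BishopEW}. The next lemma is standard.

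\begin{Lemma}\label{LemBishop}
For admissible $(a,b)$, equation~\eqref{Bishop} has a unique solution, which is the limit of Picard iteration. It is smooth in $(s,c)$, and depends continuously on $(a,b)$ in the $C^\infty$ topology. It parametrizes the boundary of a holomorphic disk $D_c$ attached to $P_{a,b}$. Conversely, every smooth holomorphic disk attached to $P_{a,b}$ and sufficiently $C^1$-close to $\Phi_0(0,\cdot)$ is a reparametrization of a unique $D_c$.
\end{Lemma}

\begin{proof}
The unknown $U:=(t-s,y)$ is the fixed point of a contraction of $L^2$, because $\Hi$ has norm $1$ and $(a,b)$ has a small Lipschitz constant. By the implicit function theorem at $a=b=0$, it lies in $H^2$. The linearization is $I+\Hi\mathsf M$, where $\mathsf M$ is the Jacobian matrix of $(a,b)$ along the solution. This operator is invertible on $L^2$. If $U\in H^r$ with $r\geqslant2$, then $\mathsf M\in H^r$, and difference quotients show that the operator is invertible on $H^r$. Differentiating~\eqref{Bishop} gives $(I+\Hi\mathsf M)\partial_sU\in H^r$, so $U\in H^{r+1}$. Thus $U$ is smooth, and the implicit function theorem in each $H^r$ gives the dependence on $c$ and on $(a,b)$.

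Along the solution, $a+i\Hi a$ and $b+i\Hi b$ have no negative frequencies. With $\lambda={\rm e}^{is}$, the functions
\begin{equation}\label{disk}
h:=i(a+i\Hi a),\qquad\Lambda:=\lambda{\rm e}^{ih},\qquad Z:={\rm e}^{ikh/2}\big(c(\lambda)+i\lambda^{k/2}(b+i\Hi b)\big)
\end{equation}
therefore extend holomorphically to $\D$. On the circle they give $\tau=t+ia$ and $w=y+ib$. This is the disk $D_c$.

Conversely, let $(\Lambda,Z)$ be a disk as in the statement. There is a unique M\"obius reparametrization for which $\Lambda(0)=0$ and $\Lambda'(0)>0$. Then $\Lambda=\lambda{\rm e}^{ih}$ with $h$ holomorphic and $\operatorname{Re}h(0)=0$. On the circle $h=t-s+ia$, which gives the first equation in~\eqref{Bishop}. The function
\[
c:={\rm e}^{-ikh/2}Z-i\lambda^{k/2}(b+i\Hi b)=\lambda^{k/2}(y+\Hi b)
\]
extends holomorphically, and $\lambda^{-k/2}c$ is real on the circle. So $c\in V$, and the second equation follows.
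\end{proof}

For $p\in P_{a,b}$, let $S_p:=\{c\colon p\in\partial D_c\}$.

\begin{Proposition}\label{PropAll}
Near any point, a manifold with a smooth Lax system has $V$-valued coordinates $c$ in which the foliation $\mathcal F$ is given by the fibers of the map $(c,s)\mapsto(t,y)$ of~\eqref{Bishop}, after a reparametrization of the circles. In particular, the distinguished submanifolds are locally the $S_p$. The pair $(a,b)$ may be taken arbitrarily small and supported arbitrarily near $y=0$, and the coordinate of the given point may be taken arbitrarily near $0$.
\end{Proposition}

\begin{proof}
In Theorem~\ref{ThmMain}, $\iota_\eps(P_0)=P_{a,b}$ with $(a,b)\to0$ as $\eps\to0$. If $B$ is small, Lemma~\ref{LemBishop} shows that $F_\eps(x,\cdot)$ is a reparametrization of $D_{c_\eps(x)}$. By the formulas in its proof, the reparametrization and $c_\eps$ are smooth in $x$, and $c_\eps\to{\rm id}$ in $C^\infty$. So $c_\eps$ is a chart for small $\eps\neq0$, and Theorem~\ref{ThmMain}(3) gives the claim.
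\end{proof}

\section{Transforming local solutions into global ones}\label{SecGlobal}

We quote the three constructions of LeBrun and Mason.

\begin{Theorem}[\cite{LM02,LM07,LM09}]\label{ThmLM}
\leavevmode
\begin{enumerate}\itemsep=0pt
\item[{\rm(EW)}] Let $P\subset\CP^1\times\CP^1$ be the graph of an orientation-reversing diffeomorphism $\psi$ of $\CP^1$. The holomorphic disks attached to $P$ which represent the generator of $H_2\big(\CP^1\times\CP^1,P\big)\cong\mathbb Z$ form a manifold $S^2\times\R$. It carries a smooth, conformally compact, globally hyperbolic Einstein--Weyl structure with closed spacelike geodesics.
\item[{\rm(SD)}] Let $P$ be a smooth small perturbation of $\RP^3\subset\CP^3$. The holomorphic disks attached to $P$ which are close to halves of real projective lines form a manifold $S^2\times S^2$. It carries a smooth self-dual conformal structure of signature $(2,2)$ with closed null geodesics.
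\item[{\rm(P)}] Let $P$ be a smooth small perturbation of $\RP^2\subset\CP^2$. The analogous disks form a sphere $S^2$ which carries a Zoll projective structure.
\end{enumerate}
In each case, the distinguished submanifolds are the sets of disks whose boundary contains a given point of $P$.
\end{Theorem}

Case (P) is stated in~\cite{LM02} with finite differentiability. For smooth $P$, the family of disks is smooth by Lemma~\ref{LemBishop}, applied near each real line. The projective structure is then smooth by Lemma~\ref{LemDet}.

\begin{Proposition}\label{PropChart}
In the three cases {\rm(EW)}, {\rm(SD)}, {\rm(P)}, and for all admissible $(a,b)$, the disks $D_c$ form an open subset of one of the manifolds of Theorem~{\rm\ref{ThmLM}}, with $c$ as a chart.
\end{Proposition}

\begin{proof}
Let $k=1$, and embed $\C^{n+1}$ in $\CP^{n+1}$ by $(\Lambda,Z)\mapsto[1:\Lambda:Z]$. Then $P_0$ is the affine part of the copy of $\RP^{n+1}$ fixed by
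\[
[X_0:X_1:X']\longmapsto\big[\bar X_1:\bar X_0:\bar X'\big],
\]
and the disks $\Phi_0(c,\cdot)$ are halves of real lines. Since $(a,b)$ has compact support, the closure $P$ of $P_{a,b}$ is a smooth small perturbation of this $\RP^{n+1}$.

For type $(1,2)$, embed $\C^2$ in $\CP^1\times\CP^1$ by $(\Lambda,Z)\mapsto(\Lambda+Z,\Lambda-Z)$. The part $|y|\leqslant\frac12$ of $P_0$ becomes the graph of
\[
r{\rm e}^{it}\longmapsto(2-r){\rm e}^{it},\qquad\tfrac12\leqslant r\leqslant\tfrac32.
\]
Extend this to an orientation-reversing diffeomorphism $\psi_*\big(r{\rm e}^{it}\big)=R(r){\rm e}^{it}$ of $\CP^1$, with $R'<0$ and $R(r)=1/r$ near $0$ and $\infty$. Replace this part of the graph of $\psi_*$ with the corresponding part of $P_{a,b}$. The change is $C^1$-small, so the result is the graph $P$ of an orientation-reversing diffeomorphism $\psi$. The disks $D_c$ are deformations of $\lambda\mapsto(\lambda,\lambda)$. Moreover, $\psi_*$ is isotopic, relative to the unit circle, to the inversion $u\mapsto1/\bar u$, for which this disk is a point of de Sitter space. Hence the $D_c$ represent the generator.

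In all cases, we have a smooth map from the ball of parameters $c$ to a moduli space of disks of the same dimension. It is injective, because the parametrizations~\eqref{disk} are normalized and determine $c$. It is an immersion, because the normal variation of $D_c$ in the direction $\dot c$ is close to $\dot c(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmGlobal}]
By Propositions~\ref{PropAll} and~\ref{PropChart}, a neighborhood of the given point is diffeomorphic to an open subset of a manifold of Theorem~\ref{ThmLM}, by a map which preserves the distinguished submanifolds. By Lemma~\ref{LemDet}, this map is an isomorphism of geometries.

Now let finitely many germs be given. In case (SD), choose pairwise disjoint real lines in $\RP^3$, one for each germ. After a real projective transformation, each germ is produced by an arbitrarily small perturbation of $\RP^3$, supported arbitrarily near its line. We make all these perturbations at once.

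In case (EW), the germs give diffeomorphisms $\psi_j$, and only the restriction of $\psi_j$ to the closed disk $\Delta_j=\{|u|\leqslant2\}$ matters. By M\"obius transformations of the two factors, chosen separately for each $j$, we make the $\Delta_j$ pairwise disjoint, and also the $\psi_j(\Delta_j)$. By the disk theorem, the maps $\psi_j|_{\Delta_j}$ extend to a single orientation-reversing diffeomorphism $\psi$. It is homotopic to $\psi_j$ relative to $\Delta_j$, so all our holomorphic disks still represent the generator. The manifold associated with $\psi$ therefore contains all the germs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmODE}]
Existence and uniqueness are contained in Lemma~\ref{LemBishop}. The curves are graphs $y=y(t;c)$, close in $C^\infty$ to $c_0+c_1\cos t+c_2\sin t$. So for each $t$, the map $c\mapsto(y,y',y'')$ is a diffeomorphism onto its image, and the curves are the solutions of a third order ODE. By Proposition~\ref{PropChart}, its solution space has an Einstein--Weyl structure for which the $S_p$ are totally geodesic null surfaces. Cartan's theorem gives (1).

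Conversely, let $H$ be a smooth solution of $\mathsf W\equiv0\equiv\mathsf C$. Cartan's theorem identifies the plane locally with the leaf space of the foliation $\mathcal F$ of an Einstein--Weyl structure. Proposition~\ref{PropAll} identifies this leaf space locally with $P_{a,b}$, and the solutions with the curves $\partial D_c$. This is the required point equivalence. The last assertion of (2) follows from Proposition~\ref{PropAll} and Lemma~\ref{LemDet}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorAn}]
Represent the structure as in Proposition~\ref{PropAll}, on a subset of $|c|<\frac1{16}$ and with $(a,b)$ supported in $|y|\leqslant\frac18$. Approximate $(a,b)$ in $C^\infty$ on $|y|\leqslant\frac14$ by real polynomials in $y$, $\cos(t/2)$, $\sin(t/2)$ with the required symmetry. Multiply them by a fixed even cutoff function of $y$, equal to $1$ for $|y|\leqslant\frac18$ and supported in $|y|\leqslant\frac14$. By Proposition~\ref{PropChart}, the resulting admissible pairs define solutions on $|c|<\frac1{16}$. By Lemmas~\ref{LemBishop} and~\ref{LemDet}, these converge in $C^\infty$ to the given one.

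It remains to see that they are analytic. The curves stay in $|y|<\frac18$, where the data are polynomial. The translate $U(\cdot+s_0;c)$ solves~\eqref{Bishop} with the explicit occurrences of $s$ replaced by $s+s_0$. This is an equation in $H^2$ which is real analytic in $(U,c,s_0)$ and has an invertible linearization. By the analytic implicit function theorem and evaluation at $s=0$, the function $U(s_0;c)$ is analytic in $(s_0,c)$. By Lemma~\ref{LemDet}, the geometry is analytic too.
\end{proof}

\end{document}
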